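\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathsf P}
\newcommand{\E}{\mathsf E}
\newcommand{\po}{P_\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Q}{\mathcal Q}
\newcommand{\En}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cross}{\operatorname{Cross}}
\newcommand{\Circ}{\operatorname{Circ}}
\newcommand{\Plus}{\operatorname{Plus}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title[Sinai's random walk in dimension two]{Localization transition for Sinai's random walk\\ in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
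\subjclass[2020]{60K37, 60G60, 60K35}
\keywords{Sinai's walk, random environment, Gaussian free field, localization, annealed return probability, effective resistance}

\begin{abstract}
We study the planar version of Sinai's walk, whose potential is $\beta$ times the discrete Gaussian free field. We prove that it has a localization transition at $\beta=2$. If $\beta>2$, the quenched law of the position at time $n$ is essentially carried by a bounded number of sites, as in Golosov's theorem. If $\beta\le 2$, all its atoms tend to zero. For every $\beta>0$ we also determine, up to multiplicative constants, the displacement and the annealed return probability. The main step is the tightness of crossing resistances at every strength of the disorder. Its proof combines Russo--Seymour--Welsh theory, a length--area inequality and hypercontractivity.
\end{abstract}

\maketitle
\tableofcontents

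\section{Introduction and statement of the main results}

\subsection{Presentation of the model}
Sinai's walk is the nearest neighbour random walk on $\Z$ for which the edge $\{x,x+1\}$ has conductance $e^{-V(x)}$, where the \emph{potential} $V$ is a two-sided centred random walk. When the steps of $V$ are bounded and nondegenerate, three theorems describe the position at time $n$. Sinai \cite{Sinai} showed that it is of order $(\log n)^2$. Golosov \cite{Golosov}, working on the half-line, showed that it lies at a tight distance from a site determined by the potential. Devulder \cite{Devulder} proved an annealed local limit theorem, by which the annealed return probability is equivalent to a constant times $(\log n)^{-2}$.

A random walk with Gaussian steps is the discrete Gaussian free field on $\Z$. In this paper we study displacement, localization and the return probability when the potential is the free field on $\Z^2$. Thus, from now on, the \emph{environment} $\omega=(V(x))_{x\in\Z^2}$ is the centred Gaussian field with $V(0)=0$ and
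\begin{equation}\label{eq:gff}
\E\big[(V(x)-V(y))^2\big]=\frac1{2\pi}\int_{[-\pi,\pi]^2}\frac{|e^{i\xi\cdot x}-e^{i\xi\cdot y}|^2}{4-2\cos\xi_1-2\cos\xi_2}\,d\xi=2\log(1+|x-y|)+O(1).
\end{equation}
Its law is $\p$. We fix $\beta>0$ and set, for an edge $e=\{x,y\}$ and a site $x$,
$$
V(e):=\tfrac12\big(V(x)+V(y)\big),\qquad c(e):=e^{-\beta V(e)},\qquad \mu(x):=\sum_{e\ni x}c(e).
$$
Under the \emph{quenched law} $\po^x$, the Markov chain $(S_n)_{n\ge0}$ starts from $x$ and jumps from a site $y$ to a neighbour $z$ with probability $c(\{y,z\})/\mu(y)$. It is reversible with respect to $\mu$. We write $\po:=\po^0$, and the \emph{annealed law} is $\PP[\cdot]:=\int\po[\cdot]\,\p(d\omega)$. Since $V$ has stationary increments, the transition probabilities form a stationary field.

\subsection{Main results}
The letters $c$ and $C$, when they denote constants, are positive, may depend on $\beta$ and may change from line to line. We write $a\asymp b$ if $ca\le b\le Ca$. Our main result says exactly when Golosov's phenomenon survives in the plane.

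\begin{thm}\label{th:loc}
{\bf (i)} Assume that $\beta>2$. For every $\e>0$ there is $K<\infty$ with the following property. For every $n$ there is a set $\mathcal A_n\subset\Z^2$ of at most $K$ sites, depending only on the environment, such that
$$\PP(S_n\in\mathcal A_n)\ge1-\e .$$
{\bf (ii)} Assume that $0<\beta\le2$. Then $\max_x\po(S_n=x)\to0$ in $\p$-probability as $n\to\infty$.
\end{thm}

Since $\po(S_n\in\mathcal A_n)^2/K\le\sum_x\po(S_n=x)^2\le\max_x\po(S_n=x)$, we obtain:

\begin{cor}
Let $S$ and $S'$ be two independent walks from $0$ in the same environment. The annealed probability of $\{S_n=S'_n\}$ is bounded away from $0$ if $\beta>2$, and tends to $0$ if $\beta\le2$.
\end{cor}

The next theorem gives the scale which replaces $(\log n)^2$. For $n\ge2$, let
$$
r_n:=\begin{cases}
n^{2/(4+\beta^2)}&\text{if }\beta<2,\\
n^{1/4}(\log n)^{1/8}&\text{if }\beta=2,\\
n^{1/(2\beta)}(\log n)^{3/8}&\text{if }\beta>2.
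\end{cases}
$$

\begin{thm}\label{th:scale}
Let $\beta>0$.

\noindent{\bf (i)} For every $\e>0$ there is $A<\infty$ such that, for all large $n$,
$$\PP\Big(r_n/A\le|S_n|\le\max_{m\le n}|S_m|\le Ar_n\Big)\ge1-\e .$$
{\bf (ii)} For $n\ge 2$, we have $\PP(S_{2n}=0)\asymp r_n^{-2}$.
\end{thm}

Both theorems rest on a result about the environment alone. For a rectangle $\Q$ with corners in $\Z^2$, let $R(\Q)$ be the effective resistance between its two vertical sides, in the network formed by the edges of $\Q$. Let $\overline V(\Q)$ be the average of $V(e)$ over these edges.

\begin{thm}\label{th:res}
For every $\beta>0$, $A\ge1$ and $p\in\R$,
$$\sup_{\Q}\ \E\Big[\big(R(\Q)\,e^{-\beta\overline V(\Q)}\big)^p\Big]<\infty ,$$
where the supremum is over all rectangles whose aspect ratio lies in $[1/A,A]$.
\end{thm}

Castillo and Le Doussal \cite{CLD} predicted that the dynamical exponent of this model freezes. In our normalization it should equal $\psi:=2+\beta^2/2$ for $\beta\le2$ and $\psi:=2\beta$ for $\beta\ge2$. The closest rigorous work is that of Biskup, Ding and Goswami \cite{BDG}, who study exactly the present walk. They prove that it is recurrent, that the resistance between two sites at distance $r$ is $r^{o(1)}$, that the mean exit time from a box of side $r$ is $r^{\psi+o(1)}$, and that the quenched return probability is $n^{-1+o(1)}$. Estimates with such corrections cannot decide whether a bounded number of sites carries the walk, which is why we need Theorem \ref{th:res}. Notice that the annealed return probability in Theorem \ref{th:scale} is polynomially larger than the quenched one.

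More recently, Armstrong, Bou-Rabee and Kuusi \cite{ABK} constructed the scaling limit of a diffusion in a log-correlated potential in every dimension $d\ge2$, with polynomial bounds on the effective diffusivity, when the disorder is small. Our results hold at every strength of the disorder, and the localized phase lies outside the perturbative regime. On the other hand, we do not prove that $S_n/r_n$ converges in law, nor that $r_n^2\,\PP(S_{2n}=0)$ converges.

The corresponding transition for the measure $\mu$ is known from the theory of Gaussian multiplicative chaos \cite{Kahane,DRSV1,DRSV2,MRV}, and we use it as an input. To our knowledge, the transition for the walk is new, as are Theorems \ref{th:scale} and \ref{th:res} beyond small disorder.

\subsection{Organization of the proof and of the paper}
In Section \ref{sec:cross} we introduce an auxiliary potential which is exactly self-dual, and show that long rectangles have bounded resistance with positive probability. This follows Tassion's argument \cite{Tassion}, which was first adapted to resistances in \cite{BDG}.

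Section \ref{sec:res} proves Theorem \ref{th:res} and contains the main idea. Let $\sigma^2$ be the largest variance of the logarithm of a crossing resistance, up to a given scale. This variance is a sum over $J\ge1$ of terms measuring how much the dissipated energy concentrates on boxes of relative size $2^{-J}$. Hypercontractivity, used as in \cite{BKS,Chatterjee}, bounds the $J$-th term by $C/J$. A discrete form of Morrey's length--area argument \cite{Morrey} bounds it by $C\exp(-cJe^{-C(1+\sigma)})$. Neither bound suffices alone, but together they give $\sigma^2\le C(1+\sigma)$. Self-improving variance bounds of a different kind appear in Liouville first passage percolation \cite{DDDF}, from which we borrow the percolation argument for the tails.

In Section \ref{sec:walk} we estimate exit times and show that the quenched law of $S_n$ is uniformly absolutely continuous with respect to $\mu$ on a box of side of order $r_n$. Section \ref{sec:proofs} proves Theorems \ref{th:loc} and \ref{th:scale}. The estimates on $\mu$ are proved in Section \ref{sec:env}, which does not depend on Sections \ref{sec:res}--\ref{sec:proofs}.

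\section{Extremal length, auxiliary potential and crossing estimates}\label{sec:cross}

We write $B(x,r):=x+[-r,r]^2$ and $B_r:=B(0,r)$, and use the same notation for the sites in these boxes. An edge is identified with its midpoint, and with the dual edge which crosses it.

\subsection{Extremal length}
A \emph{family} is a finite nonempty collection of finite nonempty sets of edges. Given conductances $c(e)>0$, define for a family $\Gamma$
\begin{equation}\label{eq:lambda}
\lambda(\Gamma):=\sup_{\rho\ge0}\ \frac{\min_{\gamma\in\Gamma}\sum_{e\in\gamma}\rho(e)}{\big(\sum_e c(e)\rho(e)^2\big)^{1/2}} .
\end{equation}
This quantity is nonincreasing in the conductances and homogeneous of degree $-1/2$. If $\Gamma$ consists of the paths joining two disjoint sets in a finite network, then $\lambda(\Gamma)^2$ is the effective resistance between these sets \cite{Duffin}. We refer to \cite{LP} for the other standard facts on networks.

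We say that $\Gamma$ is obtained by \emph{gluing} $\Gamma_1,\dots,\Gamma_m$ if every union $\gamma_1\cup\dots\cup\gamma_m$ with $\gamma_i\in\Gamma_i$ contains a member of $\Gamma$. In that case \eqref{eq:lambda} gives
\begin{equation}\label{eq:glue}
\lambda(\Gamma)\le\lambda(\Gamma_1)+\dots+\lambda(\Gamma_m).
\end{equation}
Normalizing the numerators in \eqref{eq:lambda} to $1$ and taking the maximum of the functions $\rho$, we also get
\begin{equation}\label{eq:split}
\lambda(\Gamma_1\cup\dots\cup\Gamma_m)^{-2}\le\lambda(\Gamma_1)^{-2}+\dots+\lambda(\Gamma_m)^{-2}.
\end{equation}
For $u:\Z^2\to\R$, let $|\nabla u|(\{x,y\}):=|u(x)-u(y)|$ and $\En(u):=\sum_ec(e)|\nabla u|(e)^2$. By \eqref{eq:lambda},
\begin{equation}\label{eq:short}
\text{some }\gamma\in\Gamma\text{ satisfies }\ \sum_{e\in\gamma}|\nabla u|(e)\le\lambda(\Gamma)\,\En(u)^{1/2}.
\end{equation}

Let $\Cross(a,b)$ be the family of paths in $[0,a]\times[0,b]$ joining its vertical sides. Let $\Circ(x,t)$ be the family of circuits which surround $x$ in the annulus $\{t\le|\cdot-x|_\infty\le2t\}$. It is obtained by gluing four translated or rotated copies of $\Cross(4t,t)$. The dual lattice carries the conductances $1/c(e)$, and $\lambda^*$ denotes \eqref{eq:lambda} for them. By planar duality, the left--right resistance of $[0,a]\times[0,b]$ is the inverse of the top--bottom resistance of the dual rectangle $[\frac12,a-\frac12]\times[-\frac12,b+\frac12]$.

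\subsection{A self-dual potential}
Let $q=\phi*\phi$, where $\phi\ge0$ is a smooth, radial and radially nonincreasing function on $\R^2$, chosen so that $q(0)=1$ and $q(x)=0$ for $|x|\ge1/2$. Let $X_0,X_1,\dots$ be independent smooth centred Gaussian fields on $\R^2$ with
$$
\E[X_j(x)X_j(y)]=\int_{2^j}^{2^{j+1}}q\Big(\frac{x-y}t\Big)\frac{dt}t,\qquad\text{and let}\qquad Y_k:=\sum_{0\le j<k}X_j .
$$
The covariance of $X_j$ vanishes at distances at least $2^j$, and that of $Y_k$ at distances at least $2^{k-1}$. For a field $U$, we write $\lambda_U$ and $\lambda_U^*$ when $c(e)=e^{-\beta U(e)}$.

The law of $Y_k$ is invariant under isometries and under change of sign. Hence the dual network has the same law as the primal one. The covariances are nonnegative, so decreasing events are positively correlated by Pitt's theorem \cite{Pitt}. This applies to all events of the form $\{\lambda_{Y_k}(\Gamma)\le M\}$.

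For $j\le k$, let $O_{j,k}(x)$ be the oscillation of $Y_k-Y_j$ on $B(x,2^{j+4})$. Then $O_{j,k}(x)\le C\sum_{i=j}^{k-1}2^{j-i}G_i$, where the variables $G_i:=2^i\sup_{B(x,2^{i+4})}|\nabla X_i|$ are i.i.d.\ and have Gaussian tails. Consequently there is a constant $C_0$ such that, for $v\ge0$ and $1\le J\le k$,
\begin{equation}\label{eq:osc}
\p\big[O_{j,k}(x)>v\big]\le Ce^{-cv^2},\qquad \p\Big[\sum_{i=k-J}^{k}O_{i,k}(x)>C_0J\Big]\le e^{-3J}.
\end{equation}

\subsection{Crossing long rectangles}
\begin{prop}\label{prop:rsw}
There is $M<\infty$ such that, for every $k\ge0$,
$$\p\big[\lambda_{Y_k}(\Cross(4\cdot2^k,2^k))\le M\big]\ge1/M .$$
\end{prop}

\begin{proof}
Call a family $\Gamma$ \emph{cheap at scale $k$} if $\p[\lambda_{Y_k}(\Gamma)\le M]\ge1/M$ for a constant $M$. The following rules change $M$ into another constant which does not depend on the scales.
\begin{itemize}
\item The image of a cheap family under a symmetry of the lattice is cheap.
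\item Gluing a bounded number of cheap families gives a cheap family, by \eqref{eq:glue} and Pitt's theorem.
\item If a union of a bounded number of families is cheap, so is one of them, by \eqref{eq:split}.
\item A family which is cheap at scale $k$ and lives in a box of side $C2^k$ is cheap at all scales $m\ge k$, uniformly in $m$. Indeed $Y_m-Y_k$ is independent of $Y_k$. By symmetry and \eqref{eq:osc}, it is bounded above by a constant on the box with probability at least $1/4$.
\end{itemize}
Each assertion of cheapness below uses a bounded number of these rules. For example, suppose that $\Cross(3\cdot2^k,2\cdot2^k)$ is cheap at scale $k$. Glue overlapping translates of it with vertical crossings of the overlaps. This shows that $\Cross(A2^k,2^{k+1})$ is cheap at scale $k$ for each fixed $A$, and hence that $\Circ(x,2^{k+1})$ is cheap at scale $k+1$.

\step{First step: endpoints of square crossings.}
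Let $k\ge1$ and $s=2^k$. For an interval $I$, let $H_k(I)$ be the family of paths in $B_s$ from the left side to $\{s\}\times I$. By self-duality, $\p[\lambda_{Y_k}(\Cross(2s+1,2s))\le1]\ge1/2$. By \eqref{eq:split} and reflection, it follows that $\p[\lambda_{Y_k}(H_k([0,s]))\le2]\ge1/4$. Let $a_k$ be the largest integer $a\in[1,s/2]$ such that
$$\p\big[\lambda_{Y_k}(H_k([a-1,s]))\le5\big]\ge1/16 .$$
If $a_k<s/2$, then maximality and \eqref{eq:split} give
\begin{equation}\label{eq:ak}
\p\big[\lambda_{Y_k}(H_k([a_k,s]))\le5\big]<\tfrac1{16},\qquad
\p\big[\lambda_{Y_k}(H_k([0,a_k-1]))\le4\big]\ge\tfrac3{16}.
\end{equation}
Let $\mathcal X_k$ be the family of connected sets of edges in $B_s$ which meet each vertical side both at a height $\ge a_k-1$ and at a height $\le-(a_k-1)$. It is cheap at scale $k$, being obtained by gluing four reflections of $H_k([a_k-1,s])$ and the vertical crossings of $B_s$.

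\step{Second step: good scales.}
Say that $k\ge2$ is \emph{good} if $a_k=2^{k-1}$ or $a_k\le4a_{k-1}$. We show that $\Cross(3s,2s)$ is then cheap at scale $k$.

Assume that $a_k=s/2$. Take a member of $\mathcal X_k$ and a member of its translate by $(0,s-2)$. Both cross the strip $[-s,s]\times\R$. In view of their contacts with its right side, neither lies above the other, so they intersect. A bounded number of such translates therefore glue into a vertical crossing of $[-s,s]\times[0,3s]$.

Assume now that $a_k<s/2$ and $a_k\le4a_{k-1}$. Cut $[0,a_k-1]$ into at most four intervals. By \eqref{eq:ak}, $H_k(I)$ is cheap for some $I\subset[y,y+a_{k-1}-1]$ with $0\le y\le s/2$. Translate $\mathcal X_{k-1}$ to the square $[0,s]\times[y-s/2,y+s/2]$. Each of its members meets the right side of $B_s$ weakly above and weakly below $I$, so it meets every path of $H_k(I)$. Likewise it meets every path of the mirror image of $H_k(I)$ in the line $\{x_1=s/2\}$. These three families glue into a crossing of $[-s,2s]\times[-s,s]$.

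\step{Third step: $a_m$ grows after a good scale.}
We claim that there is a constant $K$ such that, for each good $k$, some $m\in[k+3,k+K]$ has $a_m>2^k$. Let $l:=k+K$ and suppose that $a_m\le2^k$ for all $m\in[k+3,l]$.

For such $m$, glue $H_m([0,a_m-1])$, its mirror image in $\{x_1=2^m\}$, and $\Circ((2^m,0),2^{k+1})$. By \eqref{eq:ak} and the second step, $\Cross(4\cdot2^m,2\cdot2^m)$ is cheap at scale $m$. Put $z:=(2^l,0)$ and $\mathcal J:=3\Z\cap[k+4,l-2]$. It follows that the events
$$E_j:=\{\lambda_{Y_j}(\Circ(z,2^j))\le M\},\qquad j\in\mathcal J,$$
have probability at least $1/M$, where $M$ does not depend on $k$ or $K$.

By the finite range of the covariances, these events are independent of one another and of the restrictions of $Y_l-Y_j$ to $B(z,2^{j+1})$, $j\in\mathcal J$. Moreover $(Y_l-Y_j)(z)$ is a Gaussian random walk in $l-j$. By Donsker's theorem and \eqref{eq:osc}, with probability tending to $1$ as $K\to\infty$, at least $\sqrt K$ indices $j\in\mathcal J$ satisfy $Y_l-Y_j\le-K^{1/4}$ on $B(z,2^{j+1})$. So if $K$ is large, then with probability at least $15/16$ some $j\in\mathcal J$ has $\lambda_{Y_l}(\Circ(z,2^j))\le1$.

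Each circuit of $\Circ(z,2^j)$ contains an arc in $B_{2^l}$ from $\{2^l\}\times[2^j,2^l]$ to $\{2^l\}\times[-2^l,-2^j]$. Thus $\Circ(z,2^j)$ and $H_l([0,a_l-1])$ glue into $H_l([a_l,2^l])$. By \eqref{eq:glue} and the second inequality in \eqref{eq:ak}, $\lambda_{Y_l}(H_l([a_l,2^l]))\le5$ with probability at least $1/8$. This contradicts the first inequality in \eqref{eq:ak}, and proves the claim.

\step{Conclusion.}
The ratio $a_m/2^m$ is at most $1/2$, and it at least doubles at each scale which is not good. By the third step, a good scale is therefore followed by another one within $2K$ scales. The scale $2$ is good. Hence every $m\ge3$ lies in $[k+1,k+2K]$ for some good $k$, and $\Cross(4\cdot2^m,2^m)$ is cheap at scale $m$. The scales $m\le2$ only affect the constant.
\end{proof}

\section{Proof of Theorem \ref{th:res}}\label{sec:res}

Until Subsection \ref{sub:back}, we fix $k\ge0$, put $s:=2^k$ and $\Q:=[0,4s]\times[0,s]$, and use the conductances $e^{-\beta Y_k(e)}$. Let
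$$F_k:=2\log\lambda_{Y_k}(\Cross(4s,s))$$
be the logarithm of the left--right resistance of $\Q$. Let $u$ be the voltage on $\Q$ which equals $0$ on the left side and $1$ on the right side. Let $\theta$ be the probability measure on the edges of $\Q$ which is proportional to $c(e)|\nabla u|(e)^2$. Dirichlet's principle gives
\begin{equation}\label{eq:deriv}
\partial F_k/\partial Y_k(e)=\beta\,\theta(e).
\end{equation}

\subsection{A length--area inequality}
For $x\in\Z^2$, let $\Circ^*(x,t)$ be the translate of $\Circ(x,t)$ by $(\frac12,\frac12)$, which is a family of dual circuits. Define
$$\Delta_i(x):=\lambda_{Y_i}\big(\Circ(x,2^{i+2})\big)\ \lambda^*_{Y_i}\big(\Circ^*(x,2^i)\big).$$
The point of this product is that it does not change when a constant is added to the potential.

\begin{lem}\label{lem:area}
For $x\in\Z^2$ and $1\le i\le k-5$,
$$\theta\big(B(x,2^{i-1})\big)\le\Delta_i(x)\,e^{\beta O_{i,k}(x)}\ \theta\big(B(x,2^{i+3})\setminus B(x,2^{i-1})\big).$$
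\end{lem}

\begin{proof}
Let $t:=2^i$ and set $|\nabla u|:=0$ outside $\Q$. Let $W$ be the sum of $c|\nabla u|^2$ over the edges in $B(x,8t)\setminus B(x,t/2)$. Apply \eqref{eq:lambda} in this annulus, with $\rho=|\nabla u|$ on the primal lattice and $\rho=c|\nabla u|$ on the dual one. We get circuits $\gamma\in\Circ(x,4t)$ and $\gamma^*\in\Circ^*(x,t)$ such that
$$
\ell:=\sum_{\gamma}|\nabla u|\le\lambda_{Y_k}(\Circ(x,4t))\sqrt W,\qquad
\ell^*:=\sum_{\gamma^*}c|\nabla u|\le\lambda^*_{Y_k}(\Circ^*(x,t))\sqrt W .
$$
By monotonicity and homogeneity, $\ell\ell^*\le\Delta_i(x)e^{\beta O_{i,k}(x)}W$. So it suffices to show that the energy of $u$ in $B(x,t/2)$ is at most $\ell\ell^*$. We may assume that this box meets $\Q$.

We first check that $u$ oscillates by at most $\ell$ on $D:=B(x,3t)\cap\Q$. The sets $D$ and $D':=\Q\setminus B(x,8t)$ are connected, because $16t<s$, and $\gamma$ separates them. Since $\Q$ is simply connected, a single connected component $\alpha$ of $\gamma\cap\Q$ separates them in $\Q$. Let $y,y'\in D$ with $u(y)<u(y')$. By the maximum principle, $y$ is joined to the left side by a path on which $u\le u(y)$. This path can be continued along the left side until it reaches $D'$, so $\min_\alpha u\le u(y)$. In the same way $\max_\alpha u\ge u(y')$. Hence $u(y')-u(y)\le\ell$.

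Let $N\subset D$ be the set of sites of $\Q$ enclosed by $\gamma^*$. It contains $B(x,t/2)\cap\Q$ and meets at most one vertical side of $\Q$. Choose $y_0\in N$, on that side if there is one. At each $y\in N$, either $u$ is harmonic or $u(y)=u(y_0)$. Summation by parts therefore gives
$$
\sum_{e\subset N}c(e)|\nabla u|(e)^2=\sum_{y\in N,\ y'\in\Q\setminus N,\ y'\sim y}\big(u(y)-u(y_0)\big)\,c(\{y,y'\})\big(u(y')-u(y)\big)\le\ell\ell^* .\qedhere
$$
\end{proof}

\subsection{A self-improving bound for the variance}
\begin{prop}\label{prop:var}
We have $\sup_k\Var F_k<\infty$ and $\sup_k\E F_k<\infty$.
\end{prop}

\begin{proof}
Let $\sigma_k^2:=\max_{i\le k}\Var F_i$, which is finite by \eqref{eq:deriv}. Proposition \ref{prop:rsw} and Chebyshev's inequality give
\begin{equation}\label{eq:mean}
\E F_i\le C(1+\sigma_k),\qquad i\le k.
\end{equation}
We will show that $\Var F_k\le C(1+\sigma_k)$, with $C$ independent of $k$. Since $\sigma_k$ is nondecreasing, this implies $\sigma_k^2\le C(1+\sigma_k)$, and the proposition follows.

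For $1\le J\le k$, put $j:=k-J$ and
$$g_{J,x}:=\theta\big(B(x,2^{j+1})\big),\qquad x\in2^j\Z^2 .$$
We have $0\le g_{J,x}\le1$ and $\sum_xg_{J,x}\le25$. At most $C4^J$ of these boxes meet $\Q$.

\step{First step: two bounds on $g_{J,x}$.}
We claim that, with $D:=e^{C_1(1+\sigma_k)}$ and $C_1$ a large constant,
\begin{equation}\label{eq:two}
\max_x\E\big[g_{J,x}\big]\le Ce^{-cJ},\qquad \E\Big[\max_xg_{J,x}\Big]\le Ce^{-cJ/D}.
\end{equation}
We may assume that $J\ge12$. Then $\mathcal I:=\{j+2,j+6,j+10,\dots\}\cap[0,k-5]$ has at least $J/8$ elements. Iterating Lemma \ref{lem:area},
$$g_{J,x}\le\prod_{i\in\mathcal I}\Big(1+e^{-\beta O_{i,k}(x)}/\Delta_i(x)\Big)^{-1}.$$
Let $a>0$ and $L\ge1$. Suppose that
\begin{equation}\label{eq:count}
\sum_{i\in\mathcal I}O_{i,k}(x)\le C_0J\qquad\text{and}\qquad\#\{i\in\mathcal I:\Delta_i(x)\le L\}\ge2aJ .
\end{equation}
Then at least $aJ$ indices satisfy both $\Delta_i(x)\le L$ and $O_{i,k}(x)\le C_0/a$. Hence $g_{J,x}\le e^{-c_aJ/L}$, where $c_a>0$ depends only on $a$ and $\beta$.

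By the finite range of the covariances, the variables $\Delta_i(x)$, $i\in\mathcal I$, are independent, and so are the two factors of each of them. By \eqref{eq:glue} and self-duality, each factor is at most a sum of a bounded number of variables with the law of $e^{F_i/2}$.

Proposition \ref{prop:rsw} and Pitt's theorem thus give a constant $L$ such that $\p[\Delta_i(x)\le L]\ge1/L$. By Hoeffding's inequality and \eqref{eq:osc}, if $a$ is a small constant, \eqref{eq:count} fails with probability at most $2e^{-cJ}$. This proves the first bound in \eqref{eq:two}.

Next, fix $\e_0>0$ with $2\sqrt{\e_0}\le e^{-24}$. By \eqref{eq:mean} and Chebyshev's inequality, we can choose $C_1$ so that $\p[\Delta_i(x)>D]\le\e_0$ for $i\in\mathcal I$. The probability that this event occurs for at least half of the indices is at most $(2\sqrt{\e_0})^{\#\mathcal I}\le e^{-3J}$. So \eqref{eq:count}, with $L=D$ and $a=1/32$, holds for all relevant $x$ outside an event of probability at most $C4^Je^{-3J}\le Ce^{-J}$. This proves the second bound.

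\step{Second step: the variance.}
Let $Y'$ be an independent copy of $Y_k$. For $t\in[0,1]$, let $\theta^t$ and $g^t_{J,x}$ be computed from the field $tY_k+\sqrt{1-t^2}\,Y'$. We use two standard Gaussian facts, see \cite{Chatterjee}. The first is the interpolation formula for the variance. By \eqref{eq:deriv}, it reads
$$\Var F_k=\beta^2\int_0^1\sum_{e,e'}\E\big[Y_k(e)Y_k(e')\big]\ \E\big[\theta(e)\theta^t(e')\big]\,dt .$$
The covariance of $X_j(e)$ and $X_j(e')$ is at most $1$. It vanishes unless $e$ and $e'$ lie in a common box $B(x,2^{j+1})$ with $x\in2^j\Z^2$. Therefore
$$\Var F_k\le\beta^2\sum_{J=1}^kI_J,\qquad I_J:=\int_0^1\sum_x\E\big[g_{J,x}\,g^t_{J,x}\big]\,dt .$$
The second fact is hypercontractivity, in the form $\E[g\,g^t]\le\E[g^{1+t}]^{2/(1+t)}$ for $g\ge0$. If $0\le g\le1$, the right side is at most $\E[g]\cdot\E[g]^{(1-t)/2}$. So the first bound in \eqref{eq:two} gives
$$I_J\le C\int_0^1e^{-cJ(1-t)/2}\,dt\le C/J .$$
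On the other hand, by Cauchy--Schwarz and the second bound in \eqref{eq:two},
$$I_J\le\sum_x\E\big[g_{J,x}^2\big]\le25\,\E\Big[\max_xg_{J,x}\Big]\le Ce^{-cJ/D}.$$
We use the first estimate for $J\le D^2$ and the second for $J>D^2$, and obtain
$$\Var F_k\le C(1+\log D)+CDe^{-cD}\le C(1+\sigma_k).\qedhere$$
\end{proof}

\subsection{Moments}
\begin{lem}\label{lem:tail}
For every $p>0$, $\sup_k\E[e^{pF_k}]<\infty$.
\end{lem}

\begin{proof}
Let $3\le K\le k$, $j:=k-K$ and $t:=2^j$. Call a point $x$ of $2t\Z^2\cap([0,4s]\times[2t,s-2t])$ \emph{open} if $\lambda_{Y_j}(\Circ(x,t))\le M$. This site percolation has a bounded range of dependence. By Proposition \ref{prop:var}, its density is as close to $1$ as we wish when $M$ is large, uniformly in $j$. By the Peierls argument we can fix $M$ so that an open left--right path exists with probability at least $1-Ce^{-c2^K}$.

Circuits around two neighbouring points intersect, since the closed regions which they enclose meet and neither contains the other. So an open path yields $\lambda_{Y_j}(\Cross(4s,s))\le C4^K$ by \eqref{eq:glue}. When $K=k$, this last bound holds surely, for every $k\ge0$, because $Y_0=0$. Moreover, a union bound and \eqref{eq:osc} give
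$$\p\Big[\sup_{\Q}(Y_k-Y_j)>v\Big]\le C4^Ke^{-cv^2/(K+1)}.$$
For $v\ge3$, choose $K:=\min(k,\lceil2\log v/\log2\rceil)$. We get $\p[F_k>Cv]\le Ce^{-cv^2/\log v}$, uniformly in $k$, which proves the lemma.
\end{proof}

\subsection{Back to the free field}\label{sub:back}
For a field $U$ on the edges and a rectangle $\Q$, let $R_U$ be the left--right resistance of $\Q$ for the conductances $e^{-\beta U}$. The quantity $\widehat R_U:=R_Ue^{-\beta\overline U(\Q)}$ depends only on the increments of $U$. Let $Y_\infty:=\sum_{j\ge0}(X_j-X_j(0))$.

\begin{lem}\label{lem:couple}
There are centred Gaussian fields $\zeta$ and $\zeta'$ on the edges, with bounded variances and independent of $Y_\infty$ and $V$ respectively, such that the increments of $Y_\infty+\zeta$ and of $V+\zeta'$ have the same law.
\end{lem}

\begin{proof}
With $\hat q(\xi)=\int q(x)e^{-i\xi\cdot x}dx$, the spectral density of $Y_\infty$ is $f(\xi)=(2\pi)^{-2}\int_1^\infty\hat q(t\xi)\,t\,dt$. It decays rapidly at infinity. Since $q$ is radial and $q(0)=1$, we have $f(\xi)=(2\pi|\xi|^2)^{-1}+O(1)$.

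Let $a$ be a finitely supported function on the edges, with sum $0$. Let $\hat a_1(\xi)$ and $\hat a_2(\xi)$ be the sums of $a(e)e^{i\xi\cdot e}$ over horizontal and over vertical edges. Then
\begin{align*}
\Var\sum_ea(e)V(e)&=\frac1{2\pi}\int_{[-\pi,\pi]^2}\frac{|\hat a_1\cos(\xi_1/2)+\hat a_2\cos(\xi_2/2)|^2}{4-2\cos\xi_1-2\cos\xi_2}\,d\xi,\\
\Var\sum_ea(e)Y_\infty(e)&=\int_{[-\pi,\pi]^2}\sum_{m\in\Z^2}f(\xi+2\pi m)\,\big|(-1)^{m_1}\hat a_1+(-1)^{m_2}\hat a_2\big|^2\,d\xi .
\end{align*}
The integrands are quadratic forms in $(\hat a_1,\hat a_2)$, given by real symmetric matrices $\Sigma_V(\xi)$ and $\Sigma_Y(\xi)$ which are even in $\xi$. Every entry of both matrices equals $(2\pi|\xi|^2)^{-1}+O(1)$. So, for a large constant $v$, the matrix $\Sigma_V-\Sigma_Y+v\,\mathrm{Id}$ is bounded and nonnegative. We take it as the spectral density of $\zeta$, and $v\,\mathrm{Id}$ as that of $\zeta'$.
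\end{proof}

\begin{proof}[Proof of Theorem \ref{th:res}]
Finitely many sizes of rectangles can be ignored. Let the height of $\Q$ lie in $[2^k,2^{k+1})$. By Lemma \ref{lem:tail} and gluing, the positive moments of $R_{Y_k}$ are bounded in terms of $A$. The oscillation of $Y_\infty-Y_k$ on $\Q$ has Gaussian tails by \eqref{eq:osc}, and $\overline{Y_k}(\Q)$ has bounded variance. So $\widehat R_{Y_\infty}$ has bounded positive moments. The same argument for the dual rectangle bounds its negative moments.

Now let $\zeta$ be a centred Gaussian field with bounded variances, independent of a field $U$. Let $\theta$ be the normalized energy measure in $\Q$ for the potential $U$. The principles of Thomson and of Dirichlet give
$$
\frac{R_{U+\zeta}}{R_U}\le\sum_e\theta(e)e^{\beta\zeta(e)},\qquad \frac{R_U}{R_{U+\zeta}}\le\sum_e\theta(e)e^{-\beta\zeta(e)}.
$$
By Jensen's inequality and independence, $\widehat R_{U+\zeta}/\widehat R_U$ has bounded moments of every real order. We apply this to the two pairs of Lemma \ref{lem:couple}, and conclude by H\"older's inequality.
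\end{proof}

\section{Exit times and comparison with the reversible measure}\label{sec:walk}

From now on the conductances are $e^{-\beta V(e)}$, and $r\ge 2$ is a power of $2$. Let
$$
T(r)=T_\beta(r):=r^\psi(\log2r)^{-\chi},\qquad
\chi:=0\ \ (\beta<2),\quad \chi:=\tfrac12\ \ (\beta=2),\quad \chi:=\tfrac{3\beta}4\ \ (\beta>2).
$$
By Lemma \ref{lem:Z} below, there is $p_0\in(2/\psi,1)$ such that
\begin{equation}\label{eq:Z}
\frac{T(r)}{\mu(B_r)e^{\beta\overline V(B_r)}}\ \text{ is tight},\qquad \E\Big[\big(\mu(B_r)e^{\beta\overline V(B_r)}\big)^{p_0}\Big]\le C\,T(r)^{p_0}.
\end{equation}
Also, if $\Q\subset\Q'$ are rectangles with bounded aspect ratios and diameters $d$ and $d'$, then averaging \eqref{eq:gff} gives
\begin{equation}\label{eq:avg}
\Var\big(\overline V(\Q)-\overline V(\Q')\big)=\log(d'/d)+O(1).
\end{equation}

\subsection{Resistance from a site to a macroscopic distance}
For $z\in\Z^2$, $j\ge1$ and $t=2^j$, let $\Plus(z,j)$ be the family of unions of a horizontal crossing of $z+[-4t,4t]\times[-t,t]$ and a vertical crossing of $z+[-t,t]\times[-4t,4t]$. For $j=0$, we keep only the union of the two straight crossings through $z$. If $|z-z'|_\infty\le2^{j+1}$, each member of $\Plus(z,j)$ meets each member of $\Plus(z',j+1)$. Write $\lambda(z,j):=\lambda(\Plus(z,j))$. By Theorem \ref{th:res} and \eqref{eq:avg},
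\begin{equation}\label{eq:plus}
\lambda(z,j)^2e^{-\beta\overline V(B(z,2^j))}\quad\text{has bounded moments of every positive order.}
\end{equation}

Let $B=B(z,2^k)$ with $k\ge1$, and let $x\in B$. For $j<k$, let $z_j(x)$ be a point of $z+2^j\Z^2$ nearest to $x$, and let $z_k(x):=z$. Define
$$
\Lambda_B(x):=\sum_{j=0}^k\lambda(z_j(x),j),\qquad \Theta_j(B):=\sum_{x\in B}\mu(x)\lambda(z_j(x),j)^2,
$$
and $\Theta(B):=2\sum_{j=0}^k(k-j+1)^2\Theta_j(B)$. Any choice of one member of each $\Plus(z_j(x),j)$ forms a connected set which contains $x$ and a member of $\Plus(z,k)$. Any two members of $\Plus(z,k)$ intersect, and they leave $B$. Hence \eqref{eq:short} gives, for every function $u$ and all $x,y\in B$,
\begin{equation}\label{eq:chain}
|u(x)-u(y)|\le\big(\Lambda_B(x)+\Lambda_B(y)\big)\En(u)^{1/2},\qquad R(x,B^c)\le\Lambda_B(x)^2,
\end{equation}
where $R(\cdot,\cdot)$ denotes effective resistance in $\Z^2$. By Cauchy--Schwarz,
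\begin{equation}\label{eq:CS}
\Lambda_B(x)^2\le2\sum_{j=0}^k(k-j+1)^2\lambda(z_j(x),j)^2,\qquad\text{so that}\qquad\sum_{x\in B}\mu(x)\Lambda_B(x)^2\le\Theta(B).
\end{equation}

\begin{lem}\label{lem:Theta}
Fix $p\in(2/\psi,p_0)$. For $0\le j\le k$,
$$\E\big[\Theta_j(B)^p\big]\le C4^{k-j}T(2^j)^p\le Ce^{-c(k-j)}T(2^k)^p .$$
In particular $\E[\Theta(B)^p]\le C\,T(2^k)^p$.
\end{lem}

\begin{proof}
The variable $\Theta_j(B)$ is at most a sum of $9\cdot4^{k-j}$ terms of the form $\mu(B(z',2^j))\lambda(z',j)^2$. By \eqref{eq:Z}, \eqref{eq:plus}, stationarity and H\"older's inequality, each term has $p$-th moment at most $C\,T(2^j)^p$. The first inequality follows since $p<1$. The second holds because $T(2^j)/T(2^k)\le2^{-\psi(k-j)}(k-j+1)^\chi$ and $p\psi>2$. Summing over $j$ gives the last assertion.
\end{proof}

\subsection{A lower bound for exit times}
Let $\tau_r:=\inf\{n\ge0:S_n\notin B_r\}$.

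\begin{lem}\label{lem:exit}
For every $\e>0$ there is $A$, a power of $2$, such that for all $r$,
$$\p\big[R(B_r,B_{Ar}^c)\,\mu(B_r)\le2T(r)\big]\le\e,\qquad\PP\big(\tau_{Ar}\le T(r)\big)\le\e .$$
\end{lem}

\begin{proof}
Write $A=2^I$, $R_A:=R(B_r,B_{Ar}^c)$ and $b:=e^{\beta\overline V(B_r)}$.

\step{First step.}
We show that $R_A/b\to\infty$ in probability as $I\to\infty$, uniformly in $r$. Let $t=2^ir$ with $0\le i<I$. A path from $B_r$ to $B_{Ar}^c$ crosses, in the short direction, one of the four $4t\times t$ rectangles which cover $B_{2t}\setminus B_t$. By \eqref{eq:split}, Theorem \ref{th:res} and \eqref{eq:avg}, we get $\E[e^{\beta\overline V(B_t)}/R_A]\le C$. Thus, with probability at least $1-C/I$,
$$R_A/b\ge I^{-2}\exp\Big(\beta\max_{i<I}W_i\Big),\qquad W_i:=\overline V(B_{2^ir})-\overline V(B_r).$$
By \eqref{eq:avg}, the Gaussian sequence $(W_i)$ has covariance $\min(i,i')\log2+O(1)$. After diffusive scaling, its finite-dimensional laws converge to those of a Brownian motion, uniformly in $r$. So $\max_{i<I}W_i\ge I^{1/4}$ with probability tending to $1$, and the claim follows. Together with \eqref{eq:Z}, it gives the first inequality of the lemma for all large $A$.

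\step{Second step.}
By \eqref{eq:Z}, Lemma \ref{lem:Theta} and Theorem \ref{th:res}, there is $M\ge1$ such that, with probability at least $1-\e$,
$$\mu(B_r)\,b\ge T(r)/M,\qquad\Theta(B_r)\le MT(r),\qquad\lambda(\Circ(0,r))^2\le Mb .$$
Take $A$ so large that $R_A\ge9M^2\e^{-2}b$ with probability at least $1-\e$, and fix an environment in which these four bounds hold. We may assume that $\e<1$. By \eqref{eq:CS}, the set $\mathcal G:=\{x\in B_r:\Lambda_{B_r}(x)^2\le2M^2b\}$ satisfies $\mu(\mathcal G)\ge T(r)/(2Mb)$.

Let $x\in\mathcal G$, and let $h(y)$ be the probability that the walk from $y$ visits $x$ before $\tau_{Ar}$. Then $\En(h)=1/R(x,B_{Ar}^c)\le1/R_A$. The connected sets used for \eqref{eq:chain} join $x$ to the outside of $B_{2r}$, so they meet every circuit of $\Circ(0,r)$. By \eqref{eq:short}, there is such a circuit on which
$$1-h\le\big(\Lambda_{B_r}(x)+\lambda(\Circ(0,r))\big)R_A^{-1/2}\le3M(b/R_A)^{1/2}\le\e .$$
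The walk from $0$ meets this circuit before $\tau_{Ar}$, so $h(0)\ge1-\e$.

Starting from $x$, the number of visits to $x$ before $\tau_{Ar}$ is geometric with mean $\mu(x)R(x,B_{Ar}^c)\ge\mu(x)R_A$. So, under $\po$, the site $x$ receives fewer than $\e\mu(x)R_A$ visits before $\tau_{Ar}$ with probability at most $2\e$. By Markov's inequality, with probability at least $1-4\e$, the sites of $\mathcal G$ for which this happens carry at most half of $\mu(\mathcal G)$. In that case
$$\tau_{Ar}\ge\e R_A\,\mu(\mathcal G)/2\ge\frac{9M}{4\e}\,T(r)>T(r).$$
Hence $\PP(\tau_{Ar}\le T(r))\le6\e$, which suffices since $\e$ is arbitrary.
\end{proof}

\subsection{Absolute continuity at a fixed time}
Let $s_n$ be the smallest power of $2$ such that $T(s_n)\ge n$. For large $n$ we have $T(s_n)\asymp n$ and $s_n\asymp r_n$.

\begin{prop}\label{prop:ac}
Let $\e>0$, let $A$ be given by Lemma \ref{lem:exit}, and let $r:=As_n$. There is $\delta>0$ such that, for all large $n$ and every set $E\subset B_r$ depending only on the environment,
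$$\PP(\tau_r\le n)\le\e,\qquad\PP(S_n\in E)\le4\e+\p\big[\mu(E)>\delta\mu(B_r)\big].$$
\end{prop}

\begin{proof}
The first inequality is Lemma \ref{lem:exit}. Let $G(x)$ be the quenched mean number of visits to $x$ before $\tau_r$. It is at most the corresponding mean for the walk started at $x$. So by \eqref{eq:chain},
$$G(x)\le\mu(x)R(x,B_r^c)\le\mu(x)\Lambda_{B_r}(x)^2 .$$
Write $r=2^k$, and split the sum in \eqref{eq:CS} according to whether $j<k-J$ or $j\ge k-J$. Notice that $T(r)/n$ is bounded in terms of $A$. By Lemma \ref{lem:Theta}, if $J$ is a large constant, the first part has total $\mu$-mass at most $\e n$ with probability at least $1-\e/2$. The second part involves a bounded number of the variables $\lambda(z,j)^2$. By \eqref{eq:Z}, \eqref{eq:avg} and \eqref{eq:plus}, the product of each of them with $\mu(B_r)/n$ is tight. So there is $M$ such that, with probability at least $1-\e$,
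\begin{equation}\label{eq:G}
G(x)\le Mn\,\frac{\mu(x)}{\mu(B_r)}+G'(x)\quad(x\in B_r),\qquad\text{where }G'\ge0\text{ and }\sum_xG'(x)\le\e n .
\end{equation}

To pass from a time average to the time $n$, we use a maximal inequality. Let $P$ be the transition operator of the finite network formed by the edges which touch $B_r$. Up to time $\tau_r$, our walk coincides with the walk on this network, whose reversible measure equals $\mu$ on $B_r$. Rota's theorem \cite{Rota} states that $\|\sup_l|P^{2l}f|\|_2\le2\|f\|_2$ for a self-adjoint Markov operator. Applying it to $\mathbf 1_E$ and to $P\mathbf 1_E$, we see that $f^*:=\sup_{l\ge0}P^l\mathbf 1_E$ satisfies $\sum_{x\in B_r}\mu(x)f^*(x)^2\le8\mu(E)$.

For each $m<n$, the Markov property at time $m$ gives
$$\po(S_n\in E,\ \tau_r>n)\le E_\omega\big[f^*(S_m)\mathbf 1_{\{m<\tau_r\}}\big].$$
We average over $m$, and use \eqref{eq:G}, $f^*\le1$ and Cauchy--Schwarz:
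$$\po(S_n\in E,\ \tau_r>n)\le\frac1n\sum_xG(x)f^*(x)\le\e+M\big(8\mu(E)/\mu(B_r)\big)^{1/2}.$$
The result follows with $\delta:=\e^2/(8M^2)$.
\end{proof}

\section{Proofs of Theorems \ref{th:loc} and \ref{th:scale}}\label{sec:proofs}

\subsection{Localization and displacement}
In this subsection, $\e$, $\delta$ and $r=As_n$ are as in Proposition \ref{prop:ac}, and $n$ is large.

\begin{proof}[Proof of Theorem \ref{th:loc}]
Let $\beta>2$, and let $\mathcal A_n$ consist of the $K$ sites of $B_r$ with the largest values of $\mu$. By Lemma \ref{lem:atoms}, we can choose $K$, independently of $n$, so that $\p[\mu(B_r\setminus\mathcal A_n)>\delta\mu(B_r)]\le\e$. Proposition \ref{prop:ac} with $E=B_r\setminus\mathcal A_n$ gives $\PP(S_n\notin\mathcal A_n)\le6\e$. Finitely many values of $n$ are covered by increasing $K$. This proves (i).

Let $\beta\le2$, and let $x_n$ maximize $\po(S_n=\cdot)$. Proposition \ref{prop:ac} with $E=\{x_n\}\cap B_r$, and Lemma \ref{lem:atoms}, give $\limsup_n\E[\max_x\po(S_n=x)]\le5\e$. This proves (ii).
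\end{proof}

\begin{proof}[Proof of Theorem \ref{th:scale} (i)]
The upper bound is the inequality $\PP(\tau_r\le n)\le\e$. For the lower bound, let $t\le r/4$ be an integer. For $x\in B_{r/4}$ we have $B_{r/2}\subset B(x,r)$, so by stationarity
$$\E\bigg[\frac{\mu(B_t)}{\mu(B_r)}\bigg]=\E\bigg[\frac{\mu(B(x,t))}{\mu(B(x,r))}\bigg]\le\E\bigg[\frac{\mu(B(x,t))}{\mu(B_{r/2})}\bigg].$$
Averaging over $x\in B_{r/4}$ bounds the left side by $\#B_t/\#B_{r/4}$. We take $t=\lfloor\eta r\rfloor$ with $\eta$ small. Markov's inequality and Proposition \ref{prop:ac} then give $\PP(S_n\in B_t)\le5\e$.
\end{proof}

\subsection{The annealed return probability}
For a box $B$, let $\Pi_n(B):=\sum_{x\in B}\po^x(S_{2n}=x)$. By stationarity,
\begin{equation}\label{eq:trace}
\PP(S_{2n}=0)=\E[\Pi_n(B)]/\#B .
\end{equation}

\begin{lem}\label{lem:trace}
If $B=B(z,2^k)$ with $k\ge1$, then $\Pi_n(B)\le4+8\,\Theta(B)/n$ for all $n\ge1$.
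\end{lem}

\begin{proof}
Fix $x\in B$ and let $f(y):=[\po^x(S_{2n}=y)+\po^x(S_{2n+1}=y)]/\mu(y)$. Then $\sum_y\mu(y)f(y)=2$, and $\mu(x)f(x)=\po^x(S_{2n}=x)$ by parity. By the spectral theorem, there is a positive measure $\nu$ on $[-1,1]$ such that
$$f(x)=\int t^{2n}\,\nu(dt),\qquad\En(f)=\int t^{4n}(1+t)^2(1-t)\,\nu(dt).$$
Since $t^{2n}(1-t^2)\le1/n$, we get $\En(f)\le2f(x)/n$. By \eqref{eq:chain}, for $y\in B$,
$$f(x)\le f(y)+\big(\Lambda_B(x)+\Lambda_B(y)\big)\sqrt{2f(x)/n}\le f(y)+\tfrac12f(x)+\tfrac2n\big(\Lambda_B(x)^2+\Lambda_B(y)^2\big).$$
Averaging over $y\in B$ with weights $\mu(y)/\mu(B)$, and using \eqref{eq:CS},
$$f(x)\le\frac4{\mu(B)}+\frac4n\Big(\Lambda_B(x)^2+\frac{\Theta(B)}{\mu(B)}\Big).$$
It remains to multiply by $\mu(x)$ and to sum over $x\in B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:scale} (ii)]
It suffices to consider large $n$. Write $r=s_n=2^k$.

\step{Upper bound.}
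Starting from $B_r$, we cut a box $B$ into its four quarters whenever its radius is at least $2$ and $\Theta(B)>n$, and repeat. The final boxes cover $B_r$. Each of them has $\Pi_n\le12$, either by Lemma \ref{lem:trace} or because it has only $9$ sites. By Lemma \ref{lem:Theta} and Markov's inequality, their mean number is at most
$$1+C\sum_{j=1}^k4^{k-j}\big(T(2^j)/n\big)^p\le C,$$
because $T(2^k)\asymp n$. By \eqref{eq:trace}, $\PP(S_{2n}=0)\le Cr^{-2}$.

\step{Lower bound.}
Take $A$ from Lemma \ref{lem:exit} with $\e=1/2$. Let $\kappa$ be the largest eigenvalue of the transition operator killed outside $B_{Ar}$. Then $\Pi_n(B_{Ar})\ge\kappa^{2n}$. As a test function we use the voltage which equals $1$ on $B_r$ and $0$ outside $B_{Ar}$. This gives
$$1-\kappa\le\big(R(B_r,B_{Ar}^c)\,\mu(B_r)\big)^{-1}.$$
With probability at least $1/2$, the right side is at most $1/(2n)$, and then $\kappa^{2n}\ge1/4$. By \eqref{eq:trace}, $\PP(S_{2n}=0)\ge cr^{-2}$.
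\end{proof}

\section{Some estimates concerning the reversible measure}\label{sec:env}

For $r=2^k$, $k\ge0$, let
$$Z_r(\beta):=\sum_{e\text{ touching }B_r}e^{-\beta(V(e)-\overline V(B_r))},\qquad N_k:=\int_{B_r}e^{-\beta Y_k(x)}\,dx .$$
Notice that $Z_r(\beta)\le\mu(B_r)e^{\beta\overline V(B_r)}\le2Z_r(\beta)$.

We use two published results. For the first, consider the centred Gaussian field $U_t$ with covariance $\int_1^{e^t}q(v(x-y))\,dv/v$, and let $M_t:=\int_{[-1,1]^2}e^{\beta U_t(x)-\beta^2t/2}dx$. As $t\to\infty$, the variable
$$
M_t\ \ \text{if }\beta<2\ \text{\cite{Kahane}},\qquad
t^{1/2}M_t\ \ \text{if }\beta=2\ \text{\cite{DRSV1,DRSV2}},\qquad
t^{3\beta/4}e^{t(\beta-2)^2/2}M_t\ \ \text{if }\beta>2\ \text{\cite{MRV}}
$$
converges in law to a limit which is almost surely positive and finite. Since $N_k$ has the law of $r^{2+\beta^2/2}M_{\log r}$, it follows that
\begin{equation}\label{eq:gmc}
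N_k/T(2^k)\quad\text{and}\quad T(2^k)/N_k\quad\text{are tight.}
\end{equation}
The second is Kahane's inequality \cite{Kahane}. Let $U$ and $U'$ be centred Gaussian fields, the covariance of $U$ being pointwise at most that of $U'$. Then
$$\E\,\Phi\Big(\int e^{U-\frac12\E U^2}\Big)\le\E\,\Phi\Big(\int e^{U'-\frac12\E U'^2}\Big)$$
for every convex function $\Phi$ on $[0,\infty)$ of at most polynomial growth.

\begin{lem}\label{lem:Z}
The variables $T(r)/Z_r(\beta)$ are tight, and there is $p_0\in(2/\psi,1)$ such that $\E[Z_r(\beta)^{p_0}]\le C\,T(r)^{p_0}$.
\end{lem}

\begin{proof}
\step{First step: a moment of $N_k$.}
Let $K$ be a large integer and $m\ge0$. The box $B_{2^{m+K}}$ contains at least $c4^K$ boxes of radius $2^m$ at mutual distances at least $2^m$. The integrals of $e^{-\beta Y_m}$ over them are independent copies of $N_m$, and they are independent of $Y_{m+K}-Y_m$. By \eqref{eq:osc}, on each of these boxes the last field is at most $-\sqrt K$ with probability at least $c$. So with probability at least $c/2$, this happens on a fraction at least $c/2$ of them. Hence there is $c_1>0$, independent of $K$ and $m$, such that
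$$\p\big[N_{m+K}>e^{\beta\sqrt K}z\big]\ge c_1\min\big(1,4^K\,\p[N_m>z]\big),\qquad z>0 .$$
Let $\varphi(t):=\sup_m\p[N_m>tT(2^m)]$. By \eqref{eq:gmc}, $\varphi(t)<c_1$ for all large $t$. Since $T(2^{m+K})\le2^{\psi K}T(2^m)$, we get for such $t$
$$\varphi\big(2^{\psi K}e^{-\beta\sqrt K}t\big)\le c_1^{-1}4^{-K}\varphi(t).$$
By iteration, $\varphi(t)\le Ct^{-a}$, where
$$a:=\frac{2K\log2+\log c_1}{\psi K\log2-\beta\sqrt K}.$$
If $K$ is large, then $a>2/\psi$. As $\psi>2$, we can choose $p_0$ with $2/\psi<p_0<\min(a,1)$, and then $\E[N_k^{p_0}]\le C\,T(2^k)^{p_0}$.

\step{Second step: comparison.}
Partition the square $B_r$ into cells whose areas and diameters are of order $1$, one cell being placed near each edge which touches $B_r$. Let $U$ equal $V(e)-\overline V(B_r)$ on the cell of $e$. By \eqref{eq:gff}, the fields $U$ and $Y_k$ both have covariance $\log\big(r/(1+|x-y|)\big)+O(1)$ on $B_r$. So the covariance of either field dominates that of the other after an independent Gaussian constant of bounded variance is added to it.

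Kahane's inequality with $\Phi(z)=-z^{p_0}$ gives $\E[Z_r(\beta)^{p_0}]\le C\,\E[N_k^{p_0}]$. With $\Phi(z)=e^{-tz}$, in the other direction, it gives
$$\E\big[e^{-tZ_r(\beta)/T(r)}\big]\le\E\big[e^{-cte^{\xi}N_k/T(r)}\big],\qquad t>0,$$
where $\xi$ is an independent Gaussian variable with a fixed law. By \eqref{eq:gmc}, the right side tends to $0$ as $t\to\infty$, uniformly in $k$. So $T(r)/Z_r(\beta)$ is tight.
\end{proof}

\begin{lem}\label{lem:atoms}
If $\beta>2$, then for all $\e,\delta>0$ there is $K$ such that, for every $r$, with probability at least $1-\e$, some $K$ sites of $B_r$ carry a fraction at least $1-\delta$ of $\mu(B_r)$. If $\beta\le2$, then $\max_{x\in B_r}\mu(x)/\mu(B_r)\to0$ in probability as $r\to\infty$.
\end{lem}

\begin{proof}
For an edge $e$ which touches $B_r$, let $w(e):=e^{-(V(e)-\overline V(B_r))}\,r^{-2}(\log2r)^{3/4}$. For every $b>2$ we have $\sum_ew(e)^b=Z_r(b)/T_b(r)$. By Lemma \ref{lem:Z}, this sum and its inverse are tight.

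Let $\beta>2$, and fix $b\in(2,\beta)$. There is $M$ such that $\sum w^b\le M$ and $\sum w^\beta\ge1/M$ with probability at least $1-\e$. On this event, at most $M\eta^{-b}$ edges have $w(e)\ge\eta$. The sites which are not endpoints of these edges carry a fraction at most $2M^2\eta^{\beta-b}$ of $\mu(B_r)$. It suffices to take $\eta$ small.

Let $\beta\le2$. The variable $\max w\le(\sum w^3)^{1/3}$ is tight, and
$$\max_{x\in B_r}\frac{\mu(x)}{\mu(B_r)}\le4(\max w)^\beta\ \frac{T_\beta(r)}{Z_r(\beta)}\ \frac{r^{2\beta}(\log2r)^{-3\beta/4}}{T_\beta(r)} .$$
The last factor is at most $Cr^{-(2-\beta)^2/2}$ if $\beta<2$, and equals $1/\log2r$ if $\beta=2$. We conclude by Lemma \ref{lem:Z}.
\end{proof}

\end{document}
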